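\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\title{On damped Radon transforms over arbitrary smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^p$ improving property of averages over an arbitrary smooth
family of hypersurfaces in $\R^n$, damped by the power $1/(n+1)$ of the
rotational curvature. The model case is convolution with affine surface measure.
Without any convexity, finite type or multiplicity assumption, we show that the
operator is bounded on the whole Littman--Strichartz triangle except its vertex,
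and that every larger power of the curvature gives the vertex as well
(see Theorem~\ref{T:smooth}). Both statements are sharp. For convolution on
Gevrey hypersurfaces we find the exact exponent of the logarithmic loss at the
vertex (see Theorem~\ref{T:gevrey}).
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and let $\Phi$ be a real smooth function on an open subset of
$\R^n\times\R^n$. We assume that $\nabla_x\Phi$ and $\nabla_y\Phi$ do not vanish on
$Z=\{\Phi=0\}$, and we fix a compact set $Z_0\subset Z$. The damped Radon
transform of order $\gamma>0$ is
\begin{equation}\label{E:R}
\mathcal R_\gamma f(x)=\int_{\{y:(x,y)\in Z_0\}}f(y)\,|J(x,y)|^{\gamma}\,
\frac{d\sigma_x(y)}{|\nabla_y\Phi(x,y)|},
\end{equation}
where $\sigma_x$ is surface measure on $\{y:\Phi(x,y)=0\}$ and
\[
J=\det\begin{pmatrix}0&\partial_{y_j}\Phi\\
\partial_{x_i}\Phi&\partial_{x_i}\partial_{y_j}\Phi\end{pmatrix}
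\]
is the rotational curvature of Phong and Stein~\cite{PS}. Only for
$\gamma=1/(n+1)$ is the operator independent of the choice of defining function.
If $Z_0$ is replaced by $\{x-y\in\Sigma_0\}$, where $\Sigma_0$ is a compact subset
of a hypersurface $\Sigma$ with Gaussian curvature $K$, this invariant operator
is convolution with the affine surface measure
\begin{equation}\label{E:mu}
d\mu=|K|^{\frac1{n+1}}\one_{\Sigma_0}\,d\sigma .
\end{equation}

Write $p_0=(n+1)/n$ and $q_0=n+1$, and let $\mathbb T$ be the closed triangle with
vertices $(0,0)$, $(1,1)$ and $\mathrm V=(1/p_0,1/q_0)$. When the curvature does
not vanish, the operator maps $L^p$ to $L^q$ for all $(1/p,1/q)\in\mathbb T$, and
this range cannot be enlarged. This is due to Strichartz~\cite{Str} and
Littman~\cite{Lit} for convolutions; see~\cite[Chapter XI]{St} for the general
case. The power $1/(n+1)$ is expected to compensate exactly for the
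vanishing of the curvature. This point of view goes back to Drury~\cite{Dr90}
for curves and to Oberlin~\cite{Ob} for hypersurfaces.

The purpose of this paper is to decide to what extent that expectation is correct
for a general smooth $\Phi$. The closest earlier results are those of
Oberlin~\cite{Ob}, who proved the restricted weak type estimate at $\mathrm V$
for~\eqref{E:mu}, and of Gressman~\cite{Gr}, who proved strong type estimates for
variable families. Both assume a bound for the number of solutions of certain
systems of equations attached to the hypersurfaces. Such a bound is available for
polynomials, but it fails for general smooth functions. On the Fourier side, Sogge
and Stein~\cite{SS} obtained optimal decay on every smooth hypersurface, at the
price of a large power of $K$. Interpolation would give the invariant power
if $|K|^{1/2}d\sigma$ had optimal decay. However, Cowling, Disney, Mauceri and
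M\"uller~\cite{CDMM} showed that in high dimensions this is false even for convex
hypersurfaces of finite type. As far as we know, for $n\geq3$ and a general
smooth hypersurface the question has been open, even in the interior of $\mathbb T$.

The two approaches work in complementary ranges of frequency. Consider the part
of the operator where $|J|\geq\lambda$. At frequencies below $\lambda^{-24}$, the
kernel is dominated by that of a polynomial family, whose degree is
$O(\lambda^{-\varepsilon})$ for every $\varepsilon>0$. Here we use positivity and
no cancellation, so the obstruction of~\cite{CDMM} plays no role. At
higher frequencies, the phase is essentially quadratic on each of the pieces into
which we cut it, and the pieces are almost orthogonal. The same polynomial
bounds their overlap in phase space. Counting nondegenerate solutions by
polynomial approximation is an idea of Yomdin~\cite{Yo}. Polynomial
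approximation was also used by Li~\cite{Li} for affine Fourier restriction to smooth
surfaces in $\R^3$.

Our first theorem reads as follows.

\begin{thm}\label{T:smooth}
Let $n\geq2$ and let $\Phi$ and $Z_0$ be as above.
\begin{enumerate}
\item[(a)] The operator $\mathcal R_{1/(n+1)}$ is bounded from $L^p(\R^n)$ to
$L^q(\R^n)$ whenever $(1/p,1/q)\in\mathbb T\setminus\{\mathrm V\}$.
\item[(b)] If $\gamma>1/(n+1)$, then $\mathcal R_\gamma$ is bounded for all
$(1/p,1/q)\in\mathbb T$.
\item[(c)] The same statements hold for convolution with
$|K|^\gamma\one_{\Sigma_0}d\sigma$ on any smooth hypersurface. There is a smooth
hypersurface for which convolution with $\mu$ is unbounded from $L^{p_0}$ to
$L^{q_0}$.
\end{enumerate}
\end{thm}

The loss at the vertex can be measured more precisely. A function is of Gevrey
class $s$ if locally $|\partial^\alpha\phi|\leq C^{|\alpha|+1}|\alpha|!^s$. A
hypersurface is of Gevrey class $s$ if it is locally the graph of such a function.

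\begin{thm}\label{T:gevrey}
Let $\Sigma$ be of Gevrey class $s>1$, and put $r_s=2s(n-1)/(n+1)$. Let
$\mu_\lambda$ be the restriction of $\mu$ to $\{|K|\geq\lambda\}$. Then
\begin{equation}\label{E:gevrey}
\|f*\mu_\lambda\|_{q_0}\leq C\Big(\log\frac1\lambda\Big)^{r_s}\|f\|_{p_0},
\qquad 0<\lambda\leq\tfrac12 .
\end{equation}
Convolution with $[\log(2+|K|^{-1})]^{-r}\mu$ is bounded from $L^{p_0}$ to $L^{q_0}$
for every $r>r_s$. There is a hypersurface of Gevrey class $s$ for which it is
unbounded for every $r<r_s$.
\end{thm}

\begin{rem}\label{R:finite}
If $\Phi$ is only of class $C^k$, with $k\geq12n+2$, then (b) holds for
$\gamma>\frac1{n+1}+\frac{96}k$. It can fail for
$\gamma<\frac1{n+1}+\frac2{(k-2)(n+1)}$. Both facts are verified in Section~4.
So the extra damping has order $1/k$; we do not determine its exact value.
\end{rem}

\begin{rem}
The examples oscillate, in the manner of Sj\"olin's example for plane
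curves~\cite{Sj}, and they are not convex. We do not decide whether the vertex
estimate holds with no loss on every convex hypersurface. For convolution with a
plane curve, one can also argue by splitting the curve into convex arcs.
The new cases are $n\geq3$ and variable families.
\end{rem}

Section~2 records the invariance of the operator and constructs the examples.
In Section~3 we state a quantitative estimate and reduce it to two lemmas.
The theorems are deduced from this estimate in Section~4. Section~5 proves the
first lemma, on polynomial families, and Section~6 proves the second, on
oscillatory integral operators.

{\bf Notation} Throughout, $d=n-1$, $x=(x',x_n)\in\R^d\times\R$,
$\lr\eta=1+|\eta|$, and $\Q_R=[-R,R]^n\times[-R,R]^d$. We write $X\lesssim Y$ for
$X\leq CY$, and $X\approx Y$ if also $Y\lesssim X$. In Sections 3, 5 and 6 the
constants depend only on $n$ and on the number $A$ in~\eqref{E:A}. A solution of a
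square system of equations is called nondegenerate if the Jacobian determinant
does not vanish there.

\section{Invariance and examples}

If $\Phi$ is replaced by $g\Phi$ with $g\neq0$, then on $Z$ the determinant $J$ is
multiplied by $g^{n+1}$ and $|\nabla_y\Phi|$ by $|g|$. This proves the invariance
mentioned above. Near a point of $Z_0$ we may permute, reflect, translate and
dilate the coordinates so that $Z$ is given by $y_n=S(x,y')$ with
$(x,y')\in\Q_2$ and $\partial_{x_n}S>0$. From now on $y$ denotes a point of $\R^d$,
and $(y,t)$ a point of $\R^n$. Up to sign, the rotational curvature of $t-S(x,y)$ is
\[
J_S=\det(\nabla_xS,\ \partial_{y_1}\nabla_xS,\ \dots,\ \partial_{y_d}\nabla_xS).
\]
By compactness, $\mathcal R_\gamma$ is dominated by a finite sum of constant
multiples of operators which, in suitable coordinates, have the form
\begin{equation}\label{E:local}
f\longmapsto\int f(y,S(x,y))\,|J_S(x,y)|^\gamma\,\one_{\Q_1}(x,y)\,dy .
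\end{equation}

On the graph of a function $\phi$ we have
$K=(1+|\nabla\phi|^2)^{-(n+1)/2}\det D^2\phi$, and hence
$d\mu=|\det D^2\phi|^{1/(n+1)}dy$. Convolution corresponds to
\begin{equation}\label{E:conv}
S(x,y)=x_n-\phi(x'-y),\qquad |J_S(x,y)|=|\det D^2\phi(x'-y)| .
\end{equation}
After localizing and dilating, we may assume that $\phi$ is defined on $[-4,4]^d$
and that the measure is supported over $[-\frac12,\frac12]^d$. Then
\eqref{E:local} dominates the convolution for $x\in[-\frac12,\frac12]^n$.
When $p\leq q$, this local bound gives the global one by translation and summation
over unit cubes.

We turn to the examples. Suppose that convolution with a positive measure $\nu$
maps $L^{p_0}$ to $L^{q_0}$. If $B$ is a box, then $\one_{B-B}*\nu\geq\nu(B)$ on
$B$. This yields Oberlin's necessary condition
\begin{equation}\label{E:box}
\nu(B)\lesssim|B|^{d/(n+1)} .
\end{equation}
Fix $1<s'<s$ and a function $\psi$ of Gevrey class $s'$, supported in $[-1,1]^d$
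and equal to $1$ on $[-\frac12,\frac12]^d$. Put $\ell_j=2^{-j}$, $c_j=4\ell_je_1$,
$N_j=2^{j^2}$, and
\begin{equation}\label{E:example}
\phi(y)=\sum_{j\geq3}a_j\,\psi\Big(\frac{y-c_j}{\ell_j}\Big)\sum_{i=1}^d\cos(N_jy_i),
\qquad 0<a_j\leq N_j^{-2}.
\end{equation}
The terms have disjoint supports. Let $\Sigma_0$ be the graph of $\phi$ over
$[-1,1]^d$, and let
\[
B_j=\big(c_j+[-\ell_j/2,\ell_j/2]^d\big)\times[-da_j,da_j].
\]
On a fixed proportion of the base of $B_j$ we have $|\cos(N_jy_i)|\geq\frac12$ for
all $i$. Let $G_j\subset B_j$ be the part of the graph over this set. Then
\begin{equation}\label{E:ratio}
|K|\approx(a_jN_j^2)^d\ \text{ on }G_j,\qquad
\frac{\mu(G_j)}{|B_j|^{d/(n+1)}}\approx(N_j\ell_j)^{\frac{2d}{n+1}}
=N_j^{\frac{2d}{n+1}-o(1)} .
\end{equation}

\begin{lem}\label{L:example}
If $a_j=\exp(-N_j^{1/s})$ for large $j$, then $\phi$ is of Gevrey class $s$, and
the measure $[\log(2+|K|^{-1})]^{-r}\mu$ violates~\eqref{E:box} for every $r<r_s$.
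\end{lem}

\begin{proof}
A derivative of order $k$ of the $j$th term of~\eqref{E:example} is at most
\[
C^{k+1}a_j\max_{0\leq i\leq k}i!^{s'}\ell_j^{-i}N_j^{k-i}.
\]
We use the inequality $X^i\leq i!^{\rho}\exp(\rho X^{1/\rho})$ twice, first with
$(X,\rho)=(\ell_j^{-1},s-s')$ and then with $(X,\rho)=((2s)^{-s}N_j,s)$.
For large $j$ this gives the bound
\[
C^{k+1}k!^s\exp\big(-\tfrac12N_j^{1/s}+(s-s')2^{j/(s-s')}\big),
\]
which is summable in $j$. On $G_j$ we have $\log(2+|K|^{-1})\approx N_j^{1/s}$.
With the logarithmic weight, the ratio in~\eqref{E:ratio} therefore becomes
$N_j^{(r_s-r)/s-o(1)}$, and this tends to infinity.
\end{proof}

Lemma~\ref{L:example} proves the negative assertion of Theorem~\ref{T:gevrey}.
Its case $r=0$ proves the negative assertion of Theorem~\ref{T:smooth}.

\section{Reduction}

Let $m=12n+2$, and let $S$ be a real function with
\begin{equation}\label{E:A}
\|S\|_{C^m(\Q_2)}\leq A,\qquad \partial_{x_n}S\geq A^{-1}\ \text{ on }\Q_2 .
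\end{equation}
We consider the truncated operator
\[
T_\lambda f(x)=\int f(y,S(x,y))\,|J_S|^{\frac1{n+1}}\,
\one_{\{|J_S|\geq\lambda\}}\one_{\Q_1}\,dy .
\]

Let $P(x,y)$ be a real polynomial. We say that $P$ has \emph{multiplicity at most}
$N$, where $N\geq1$, if each of the following systems has at most $N$ nondegenerate real
solutions, for all values of the remaining variables:
\begin{subequations}
\begin{align}
\label{E:M1}&\theta\,\nabla_xP(x,y)=\xi, &&\text{with unknown }(y,\theta)\in\R^n,\\
\label{E:M2}&(\nabla_yP(x,y),P(x,y))=\eta, &&\text{with unknown }x\in\R^n,\\
\label{E:M3}&P(x,y_i)=t_i\quad(1\leq i\leq n), &&\text{with unknown }x\in\R^n.
\end{align}
\end{subequations}
If $\deg P\leq D$, B\'ezout's theorem allows us to take $N=D^n$. If moreover
$P=x_n+P_1(x',y)$, we can eliminate $\theta$ from~\eqref{E:M1} and $x_n$ from
the other two systems. Each system then has $d$ equations of degree at most $D$, so we
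can take $N=D^d$.

\begin{prop}\label{P:main}
There is $\lambda_0=\lambda_0(n,A)>0$ with the following property. Let
$0<\lambda\leq\lambda_0$, and suppose that a polynomial $P$ of multiplicity at most
$N$ satisfies
\begin{equation}\label{E:close}
\|S-P\|_{C^2(\Q_2)}\leq h:=\lambda^{24}.
\end{equation}
Then $\|T_\lambda f\|_{q_0}\lesssim N^{2/(n+1)}\|f\|_{p_0}$.
\end{prop}

We need two lemmas. The first is a version of the estimates of Oberlin and
Gressman in which the dependence on the multiplicity is explicit.

\begin{lem}\label{L:poly}
Let $P$ have multiplicity at most $N$, and assume that
$(2A)^{-1}\leq\partial_{x_n}P\leq2A$ on $\Q_2$. Then the operator
\[
T^Pf(x)=\int f(y,P(x,y))\,|J_P|^{\frac1{n+1}}\one_{\Q_2}\,dy
\]
satisfies $\|T^Pf\|_{q_0}\lesssim N^{2/(n+1)}\|f\|_{p_0}$.
\end{lem}

\begin{lem}\label{L:osc}
Assume the hypotheses of Proposition~\ref{P:main}. Let $b(x,y,\theta)$ be
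supported in the set where $(x,y)\in\Q_{3/2}$, $\frac12\leq|\theta|\leq2$ and
$|J_S|\geq\lambda/2$. Suppose that
\begin{equation}\label{E:b}
|\partial^\alpha b|\leq B\lambda^{-|\alpha|}|J_S|^{1/2},\qquad|\alpha|\leq12n .
\end{equation}
Then for every $\Lambda\geq h^{-1}$ the operator
\[
V_\Lambda f(x)=\Lambda^{n/2}\iint e^{i\Lambda\theta S(x,y)}\,b(x,y,\theta)\,
f(y,\theta)\,dy\,d\theta
\]
satisfies $\|V_\Lambda f\|_2\lesssim BN\|f\|_2$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{P:main}]
We choose three smooth functions with values in $[0,1]$. The function $\beta$ is
supported in $\Q_{3/2}$ and equals $1$ on $\Q_1$. The function $\chi$ vanishes on
$[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. The function $\omega$ is
even, is supported in $[-2,2]$, and equals $1$ on $[-1,1]$. Set
$a_\zeta=\beta\,\chi(J_S/\lambda)\,|J_S|^\zeta$. For
$0\leq\operatorname{Re}\zeta\leq\frac12$ we have
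\begin{equation}\label{E:a}
|\partial^\alpha a_\zeta|\lesssim\lr\zeta^{|\alpha|}\lambda^{-|\alpha|}
|J_S|^{\operatorname{Re}\zeta},\qquad|\alpha|\leq12n .
\end{equation}
By positivity and density, it suffices to consider $0\leq f\in C_c^\infty$. Let
$\tilde f(y,\tau)=\int f(y,t)e^{-it\tau}dt$. Then
\[
T_\lambda f(x)\leq\lim_{L\to\infty}\frac1{2\pi}\iint e^{i\tau S(x,y)}\,
a_{1/(n+1)}(x,y)\,\omega(2^{-L}h\tau)\,\tilde f(y,\tau)\,d\tau\,dy .
\]
We split the cutoff as $\omega(2^{-L}h\tau)=\omega(h\tau)+\kappa_L(\tau)$, where
\[
\kappa_L(\tau)=(1-\omega(h\tau))\,\omega(2^{-L}h\tau)
=\sum_{j=1}^L\omega_1(\tau/\Lambda_j).
\]
Here $\Lambda_j=2^j/h$ and $\omega_1(\theta)=\omega(\theta)-\omega(2\theta)$.
By Fatou's lemma, it is enough to bound the two resulting operators uniformly
in $L$.

\smallskip
\noindent{\bf Part I. Low frequencies.}
The kernel of the operator with the cutoff $\omega(h\tau)$ is
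$a_{1/(n+1)}(x,y)\,h^{-1}\check\omega((S(x,y)-t)/h)$. By~\eqref{E:close} we have
$|S-P|\leq h$ and $|J_S-J_P|\lesssim h$. If $\lambda_0$ is small, it follows that
$|J_S|\leq2|J_P|$ on the support of the kernel, and that
$(2A)^{-1}\leq\partial_{x_n}P\leq2A$ on $\Q_2$. The kernel is therefore at most
a constant times
\[
|J_P|^{\frac1{n+1}}\one_{\Q_2}\;h^{-1}\lr{(t-P(x,y))/h}^{-2}.
\]
So the low frequency part is dominated by
$\int\lr u^{-2}\,T^P[f(\cdot,\cdot+hu)]\,du$. Lemma~\ref{L:poly} and Minkowski's
inequality give the required bound.

\smallskip
\noindent{\bf Part II. High frequencies.}
Define
\[
U_zf(x)=\frac z{2\pi}\iint e^{i\tau S(x,y)}\,a_{z/2}(x,y)\,\kappa_L(\tau)\,
|\tau|^{-1+\frac{(n+1)z}2}\,\tilde f(y,\tau)\,d\tau\,dy .
\]
For fixed $L$, the kernel of $U_z$ is entire in $z$, and it is $O(|z|)$ in the strip
$0\leq\operatorname{Re}z\leq1$. The operator to be estimated is
$\frac{n+1}2U_{2/(n+1)}$. We claim that, for real $u$,
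\begin{equation}\label{E:ends}
\|U_{iu}\|_{L^1\to L^\infty}\lesssim\lr u^2,\qquad
\|U_{1+iu}\|_{L^2\to L^2}\lesssim N\lr u^{m}.
\end{equation}
Given this claim, Stein's interpolation theorem~\cite{St56} yields
$\|U_{2/(n+1)}\|_{L^{p_0}\to L^{q_0}}\lesssim N^{2/(n+1)}$, which finishes the proof.

\smallskip
\noindent{\bf Case 1.} $z=iu$, $u\neq0$.
Put $v=(n+1)u/2$. The kernel of $U_{iu}$ is $a_{iu/2}(x,y)\,k(S(x,y)-t)$, where $k$
is the inverse Fourier transform of $iu\,\kappa_L(\tau)|\tau|^{-1+iv}$, and
$|a_{iu/2}|\leq1$. The factor $\omega(2^{-L}h\tau)$ in $\kappa_L$ acts by
convolution with a function of bounded $L^1$ norm. After rescaling $\tau$, it
therefore suffices to show that
\[
\Big|\int_0^\infty e^{it\tau}(1-\omega(\tau))\,\tau^{-1+iv}\,d\tau\Big|
\lesssim\lr v+|v|^{-1},\qquad t\neq0 .
\]
Let $T=\max(2,|t|^{-1})$. The integral over $[1,2]$ is $O(1)$. On $[2,T]$ we may
replace $e^{it\tau}$ by $1$ with an error $O(1)$, and the remaining integral is at
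most $2/|v|$. On $[T,\infty)$, one integration by parts gives the bound
$C\lr v/(|t|T)\leq C\lr v$.

\smallskip
\noindent{\bf Case 2.} $z=1+iu$.
Let
\[
b=a_{z/2}(x,y)\,\omega_1(\theta)\,|\theta|^{-1+\frac{(n+1)z}2},\qquad
f_j(y,\theta)=\Lambda_j^{1/2}\,\tilde f(y,\Lambda_j\theta)\,
\one_{\{1/2\leq|\theta|\leq2\}}.
\]
By~\eqref{E:a}, the amplitude $b$ satisfies~\eqref{E:b} with
$B\lesssim\lr u^{12n}$. Also $\sum_j\|f_j\|_2^2\lesssim\|f\|_2^2$. The substitution
$\tau=\Lambda_j\theta$ gives
\[
U_zf=\frac z{2\pi}\sum_{j=1}^L\Lambda_j^{i(n+1)u/2}\,V_{\Lambda_j}f_j .
\]
By~\eqref{E:A}, $|\theta\nabla_xS|\approx1$ on the support of $b$. Let $\Pi_j$ be
the Fourier projection onto $\{C_1^{-1}\Lambda_j\leq|\xi|\leq C_1\Lambda_j\}$,
with $C_1$ large. For $\xi$ outside this annulus, the $x$-gradient of
$\Lambda_j\theta S-x\cdot\xi$ has size $\gtrsim\Lambda_j+|\xi|$. We integrate by
parts $12n$ times in $x$ and use $\lambda\geq\Lambda_j^{-1/24}$. This shows that the
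Fourier transform in $x$ of the kernel of $V_{\Lambda_j}$ is
$O(B\Lambda_j^{n/2}(\Lambda_j+|\xi|)^{-6n})$ for such $\xi$. Hence
$(1-\Pi_j)V_{\Lambda_j}$ has Hilbert--Schmidt norm $O(B\Lambda_j^{-1})$.
The annuli have bounded overlap, so Lemma~\ref{L:osc} gives
\[
\|U_zf\|_2\lesssim|z|\Big(\sum_j\|V_{\Lambda_j}f_j\|_2^2\Big)^{1/2}
+|z|B\sum_j\Lambda_j^{-1}\|f_j\|_2\lesssim|z|BN\|f\|_2 .
\]
This proves~\eqref{E:ends}.
\end{proof}

\section{Proof of the theorems}

We first recall a standard fact about polynomial approximation.

\begin{lem}\label{L:approx}
Let $g$ be defined near a closed cube in $\R^M$. There are polynomials $P_D$ of
degree at most $D$ such that, on the cube,
\[
\|g-P_D\|_{C^2}\leq
\begin{cases}
CD^{M+4-k}&\text{if $g\in C^k$ and $k>M+4$},\\
C\exp(-cD^{1/s})&\text{if $g$ is of Gevrey class $s$}.
\end{cases}
\]
The constants $C,c>0$ do not depend on $D$.
\end{lem}

\begin{proof}
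We may take the cube to be $[-1,1]^M$. Expand
$g(\cos\vartheta_1,\dots,\cos\vartheta_M)$ in a cosine series with coefficients
$g_l$, $l\in\mathbb N^M$. This periodic function has the same regularity as $g$.
So $|g_l|\leq C\lr l^{-k}$ in the first case, and $|g_l|\leq C\exp(-c|l|^{1/s})$
in the second. The term with index $l$ is $g_l$ times a product of Chebyshev
polynomials, whose $C^2$ norm is $O(\lr l^4)$ by Markov's inequality. We let $P_D$
be the sum of the terms with $l_1+\dots+l_M\leq D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
By Section~2, it remains to bound the operator~\eqref{E:local} with smooth $S$.
Lemma~\ref{L:approx} provides a polynomial satisfying~\eqref{E:close} whose degree
is $O_\varepsilon(\lambda^{-\varepsilon})$, for every $\varepsilon>0$. So
Proposition~\ref{P:main}, with $N=D^n$, gives
\begin{equation}\label{E:eps}
\|T_\lambda\|_{L^{p_0}\to L^{q_0}}\leq C_\varepsilon\lambda^{-\varepsilon},
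\qquad0<\lambda\leq1 .
\end{equation}
For $\lambda>\lambda_0$ we have used that $T_\lambda$ is dominated by
$T_{\lambda_0}$.

Let $T^{(j)}$, $j\geq1$, be the part of~\eqref{E:local} where
$2^{-j}\leq|J_S|<2^{1-j}$, and let $T^{(0)}$ be the part where $|J_S|\geq1$.
Since $\partial_{x_n}S\approx1$, Schur's test applies. Together
with~\eqref{E:eps} it gives
\[
\|T^{(j)}\|_{L^p\to L^p}\lesssim2^{-\gamma j}\quad(1\leq p\leq\infty),\qquad
\|T^{(j)}\|_{L^{p_0}\to L^{q_0}}\leq C_\varepsilon
2^{(\varepsilon+\frac1{n+1}-\gamma)j}.
\]
If $\gamma>1/(n+1)$, both bounds are summable for small $\varepsilon$, and (b)
follows by interpolation. Now let $\gamma=1/(n+1)$. Every point of
$\mathbb T\setminus\{\mathrm V\}$ has the form
$(1-\vartheta)(1/p,1/p)+\vartheta\mathrm V$ with $0\leq\vartheta<1$. At this point
the Riesz--Thorin theorem bounds the norm of $T^{(j)}$ by
$C_\varepsilon2^{(\vartheta\varepsilon-(1-\vartheta)\gamma)j}$. This is summable
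for small $\varepsilon$, which proves (a). Part (c) follows
from~\eqref{E:conv} and Lemma~\ref{L:example}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gevrey}]
Let $S$ be given by~\eqref{E:conv}. We apply Lemma~\ref{L:approx} to $\phi$ on
$[-4,4]^d$ and take $P=x_n-P_D(x'-y)$. Then~\eqref{E:close} holds with
$D\lesssim(\log1/\lambda)^s$, and $P$ has multiplicity at most $D^d$. Since
$2sd/(n+1)=r_s$, Proposition~\ref{P:main} gives~\eqref{E:gevrey}.

Next consider the part of $[\log(2+|K|^{-1})]^{-r}\mu$ where
$e^{-2^{j+1}}\leq|K|<e^{-2^j}$, $j\geq0$. By~\eqref{E:gevrey}, convolution with it
has norm $O(2^{(r_s-r)j})$, which is summable when $r>r_s$. The part where
$|K|\geq e^{-1}$ is bounded directly by~\eqref{E:gevrey}. Sharpness was shown in
Lemma~\ref{L:example}.
\end{proof}

Finally we verify Remark~\ref{R:finite}. If $S\in C^k$ and $k\geq12n+2$, then
Lemma~\ref{L:approx} with $M=2n-1$ gives an error $O(D^{-k/2})$. So we may take
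$D\lesssim\lambda^{-48/k}$, and~\eqref{E:eps} holds with $\varepsilon=96/k$. In the
other direction, take $a_j=2^{-j}N_j^{-k}$ in~\eqref{E:example}. Then
$\phi\in C^k$, and $|K|=N_j^{-(k-2)d+o(1)}$ on $G_j$. By~\eqref{E:ratio}, the
condition~\eqref{E:box} for $|K|^\gamma d\sigma$ forces
$(\gamma-\frac1{n+1})(k-2)\geq\frac2{n+1}$.

\section{Polynomial families}

This section contains the proof of Lemma~\ref{L:poly}. The method is that of
Drury~\cite{Dr84}, Oberlin~\cite{Ob} and Gressman~\cite{Gr}: the $(n+1)$st power of
the operator is bounded by an $n$-linear form, which is computed by a change of
variables. We start with an inequality for random simplices.

\begin{lem}\label{L:simplex}
If $G\geq0$ is integrable and compactly supported in $\R^d$, then
\[
\Big(\int G^{\frac n{n+1}}\Big)^{n+1}\lesssim\int_{(\R^d)^n}
|\det(v_1-v_n,\dots,v_d-v_n)|\prod_{i=1}^nG(v_i)\,dv_i .
\]
\end{lem}

\begin{proof}
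Both sides are homogeneous of degree $n$ in $G$, and they transform in the same
way under affine maps. So we may assume that $G$ is the density of a random vector
$X$ with mean zero. The function $u\mapsto\mathbb E|u\cdot X|$ is a norm. By John's
theorem, after a linear change of variables,
\[
|u|\leq\mathbb E|u\cdot X|\leq\sqrt d\,|u|,\qquad u\in\R^d .
\]
In particular $\mathbb E|X|\leq d^{3/2}$. Since $n>d$, H\"older's inequality gives
\[
\int G^{\frac n{n+1}}\leq\Big(\int G(v)\lr v\,dv\Big)^{\frac n{n+1}}
\Big(\int\lr v^{-n}dv\Big)^{\frac1{n+1}}\lesssim1 .
\]
Let $X_1,\dots,X_n$ be independent copies of $X$. The determinant in the lemma is
affine in $v_n$. By Jensen's inequality, the right-hand side is therefore at least
\[
\mathbb E|\det(X_1,\dots,X_d)|
=\mathbb E\prod_{i=1}^d\operatorname{dist}\big(X_i,
\operatorname{span}(X_1,\dots,X_{i-1})\big).
\]
The expected distance from $X$ to any fixed proper subspace is at least $1$.
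Integrating successively in $X_d,\dots,X_1$, we see that the last expectation is
at least $1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:poly}]
We may assume that $f\geq0$ is a bounded Borel function. Fix $x\in[-2,2]^n$ and
write
\[
\nabla_xP(x,y)=g(y)\,(v(y),1),\qquad g=\partial_{x_n}P\approx1 .
\]
Column operations show that $|J_P|=g^n\Delta$, where $\Delta=|\det D_yv|$. Let
$Y=\{y\in(-2,2)^d:\Delta(y)\neq0\}$. If $y\in Y$ and $v(y)=v_0$, then $(y,1/g(y))$
is a nondegenerate solution of~\eqref{E:M1} with $\xi=(v_0,1)$. Hence $v$ is at
most $N$-to-one on $Y$. Put
\[
F(y)=f(y,P(x,y))^{p_0},\qquad
G(v_0)=\sum_{y\in Y,\ v(y)=v_0}\frac{F(y)}{\Delta(y)} .
\]
By the area formula, $G\,dv$ is the image of the measure $\one_YF\,dy$ under the
map $v$. The area formula and H\"older's inequality for the finite sum also give
\[
T^Pf(x)\lesssim\int_YF^{\frac n{n+1}}\Delta^{\frac1{n+1}}\,dy
=\int\sum_{y\in Y,\ v(y)=v_0}\Big(\frac{F(y)}{\Delta(y)}\Big)^{\frac n{n+1}}dv_0
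\leq N^{\frac1{n+1}}\int G^{\frac n{n+1}} .
\]
We apply Lemma~\ref{L:simplex} and return to the variables $y$. Since $g\approx1$,
we obtain
\[
T^Pf(x)^{n+1}\lesssim N\int
\big|\det\big(\nabla_xP(x,y_1),\dots,\nabla_xP(x,y_n)\big)\big|
\prod_{i=1}^nf(y_i,P(x,y_i))^{p_0}\,dy_i .
\]
Now integrate in $x$, with $y_1,\dots,y_n\in\R^d$ fixed. The determinant is the
Jacobian of the map $x\mapsto(P(x,y_i))_{i=1}^n$. By~\eqref{E:M3}, this map is at
most $N$-to-one on the set where its Jacobian does not vanish. Therefore
\[
\|T^Pf\|_{n+1}^{n+1}\lesssim N^2\prod_{i=1}^n\iint f(y_i,t_i)^{p_0}\,dy_i\,dt_i
=N^2\|f\|_{p_0}^{n+1}.\qedhere
\]
\end{proof}

\section{Oscillatory integrals at high frequency}

In this section we prove Lemma~\ref{L:osc}. The point is that the bound must
contain no negative power of $\lambda$. We will use the following form of the inverse
function theorem, which follows from the contraction mapping principle.

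\begin{lem}\label{L:newton}
Let $F$ be a $C^1$ map from the closed ball $B(X_0,R)\subset\R^M$ to $\R^M$. Let $L$
be an invertible matrix with $\|L^{-1}\|\,\|DF-L\|\leq\frac12$ on the ball. Then $F$
is injective and $DF$ is invertible on the ball. Moreover, the image of $F$ contains
the ball of radius $R/(2\|L^{-1}\|)$ about $F(X_0)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{L:osc}]
Write $V=V_\Lambda$, $w=(y,\theta)$, $X=(x,w)\in\R^{2n}$ and $\Psi(X)=\theta S(x,y)$.
Define
\[
\pi_1(X)=(x,\nabla_x\Psi),\qquad\pi_2(X)=(w,-\nabla_w\Psi).
\]
Let $\pi_1^P$ and $\pi_2^P$ be the same maps with $P$ in place of $S$. We have
\[
|\det D\pi_1|=|\det D\pi_2|=|\det\partial_x\partial_w\Psi|=|\theta|^d|J_S| .
\]
Let $\mathcal D$ be the set where $(x,y)\in\Q_{7/4}$, $\frac14\leq|\theta|\leq3$ and
$|J_S|\geq\lambda/4$. We use two scales, $\rho=\Lambda^{-1/3}$ and
$\delta=\Lambda^{-5/12}$. Since $\Lambda\geq\lambda^{-24}$, they satisfy
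\begin{equation}\label{E:scales}
\rho\leq\lambda^8,\qquad\delta\leq\lambda^2\rho,\qquad\Lambda\rho^3=1,\qquad
\Lambda\delta^2=\Lambda^{1/6}.
\end{equation}

\smallskip
\noindent{\bf Part I. Counting preimages.}
We claim that for $i=1,2$, every $\zeta\in\R^{2n}$ has at most $N$ preimages in
$\mathcal D$ under $\pi_i$.

Let $X_0\in\mathcal D$ and $L=D\pi_i(X_0)$. Cramer's rule gives
$\|L^{-1}\|\lesssim\lambda^{-1}$. The matrix $D\pi_i$ is Lipschitz, and
by~\eqref{E:close} the maps $\pi_i$ and $\pi_i^P$ differ by $O(h)$ in $C^1$. So there
is $c_0>0$ such that Lemma~\ref{L:newton} applies to both $\pi_i$ and $\pi_i^P$, with
this $L$, on $B(X_0,R)$ for all $R\leq c_0\lambda$. Applied to $\pi_i$, it shows
that the preimages of $\zeta$ in $\mathcal D$ are $c_0\lambda$-separated. If $X_0$
is such a preimage, then $|\pi_i^P(X_0)-\zeta|\lesssim h$, which is much smaller than
$\lambda^2$. Hence the equation $\pi_i^P=\zeta$ has a nondegenerate solution in
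$B(X_0,c_0\lambda/3)$. These balls are disjoint. The equation $\pi_1^P=\zeta$ is an
instance of~\eqref{E:M1}, and $\pi_2^P=\zeta$ is an instance of~\eqref{E:M2}. This
proves the claim.

\smallskip
\noindent{\bf Part II. A single ball.}
Take a smooth partition of unity at scale $\rho$ in $\R^{2n}$, subordinate to balls
$B(c,\rho)$ whose doubles have bounded overlap. It gives decompositions
$b=\sum_cb_c$ and $V=\sum_cV_c$, with $O(\Lambda^{2n/3})$ nonzero terms. If
$b_c\neq0$, then by~\eqref{E:scales} the ball $B(c,2\rho)$ lies in $\mathcal D$,
and $|J_S|\approx|J_S(c)|$ on it. We claim that
\begin{equation}\label{E:single}
\|V_c\|_{L^2\to L^2}\lesssim B .
\end{equation}
By Taylor's formula at $c$,
\[
\Psi(x,w)=\Psi_1(x)+\Psi_2(w)+x\cdot Hw+E(x,w),\qquad
H=\partial_x\partial_w\Psi(c),
\]
where $\Lambda|\partial^\alpha E|\lesssim\rho^{-|\alpha|}$ on $B(c,\rho)$ for
$|\alpha|\leq2n+1$. For these $\alpha$, \eqref{E:b} gives
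\[
|\partial^\alpha(b_ce^{i\Lambda E})|\lesssim B|J_S(c)|^{1/2}\rho^{-|\alpha|}.
\]
So $b_ce^{i\Lambda E}$ is a superposition of plane waves of total mass
$O(B|J_S(c)|^{1/2})$. Each plane wave is the product of a unimodular function of
$x$ and a unimodular function of $w$. By Plancherel's theorem, the operator with
kernel $\Lambda^{n/2}e^{i\Lambda x\cdot Hw}$ has norm
$(2\pi)^{n/2}|\det H|^{-1/2}\approx|J_S(c)|^{-1/2}$. This
proves~\eqref{E:single}.

\smallskip
\noindent{\bf Part III. Localization in phase space.}
We use a wave packet transform, as in C\'ordoba and Fefferman~\cite{CF}. Fix a real
smooth function $\varphi$, supported in the unit ball of $\R^n$, with
$\|\varphi\|_2=1$. Set
\[
e_{w_0,\eta}(w)=\delta^{-n/2}\varphi\Big(\frac{w-w_0}\delta\Big)e^{i\Lambda\eta\cdot w},
\qquad
Wf(w_0,\eta)=\Big(\frac\Lambda{2\pi}\Big)^{n/2}\int f\,\overline{e_{w_0,\eta}}\,dw .
\]
By Plancherel's theorem, $W$ is an isometry from $L^2(\R^n)$ into $L^2(\R^{2n})$,
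so $W^*W$ is the identity. Let $\Gamma_c^i$ be the $2\delta$-neighborhood of
$\pi_i(\supp b_c)$. We claim that
\begin{equation}\label{E:tails}
\|V_cW^*(1-\one_{\Gamma_c^2})\|_{L^2\to L^2}
+\|V_c^*W^*(1-\one_{\Gamma_c^1})\|_{L^2\to L^2}\lesssim B\Lambda^{-n}.
\end{equation}

Let $(w_0,\eta)\notin\Gamma_c^2$. The integral defining $V_ce_{w_0,\eta}(x)$ has
phase $\Lambda(\Psi+\eta\cdot w)$. On the support of its integrand we have
$|w-w_0|\leq\delta$, and therefore $|\nabla_w\Psi+\eta|\geq\delta$. Since
$\nabla_w\Psi$ is bounded, it follows that
$|\nabla_w\Psi+\eta|\gtrsim\delta\lr\eta$. Each derivative of the amplitude, or of
the vector field $(\nabla_w\Psi+\eta)/|\nabla_w\Psi+\eta|^2$, costs a factor
$O(\delta^{-1})$. Each integration by parts in $w$ thus gains a factor
$(\Lambda\delta^2\lr\eta)^{-1}=\Lambda^{-1/6}\lr\eta^{-1}$. After $12n$ steps, the
kernel of $V_cW^*$ satisfies
\[
\Big(\frac\Lambda{2\pi}\Big)^{n/2}|V_ce_{w_0,\eta}(x)|
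\lesssim B\Lambda^{n}\Lambda^{-2n}\lr\eta^{-12n}.
\]
This kernel vanishes unless $x$ and $w_0$ lie in a fixed bounded set. Taking its
Hilbert--Schmidt norm, we obtain the bound for the first term in~\eqref{E:tails}.
The second term is treated in the same way, by integrating by parts in $x$ with
the phase $\Lambda(\eta\cdot x-\Psi)$.

\smallskip
\noindent{\bf Part IV. Summation.}
Let $\zeta\in\Gamma_c^i$, and choose $X_0\in\supp b_c$ with
$|\pi_i(X_0)-\zeta|\leq2\delta$. By Lemma~\ref{L:newton}, the image of
$B(X_0,\rho)$ under $\pi_i$ contains a ball about $\pi_i(X_0)$ of radius
$\gtrsim\lambda\rho$. By~\eqref{E:scales}, this radius exceeds $2\delta$ when
$\lambda_0$ is small. So $\zeta$ has a preimage in $B(c,2\rho)\subset\mathcal D$.
The balls $B(c,2\rho)$ have bounded overlap, and Part~I now gives
\begin{equation}\label{E:overlap}
\sum_c\one_{\Gamma_c^i}\lesssim N,\qquad i=1,2 .
\end{equation}
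Let $f,g\in L^2(\R^n)$. Writing $f=W^*Wf$ and $g=W^*Wg$, and
using~\eqref{E:single} and~\eqref{E:tails}, we find
\[
\Big|\int V_cf\cdot\bar g\,dx\Big|\lesssim
B\,\|\one_{\Gamma_c^2}Wf\|_2\,\|\one_{\Gamma_c^1}Wg\|_2
+B\Lambda^{-n}\|f\|_2\|g\|_2 .
\]
We sum over the $O(\Lambda^{2n/3})$ centers $c$. The Cauchy--Schwarz inequality
and~\eqref{E:overlap} bound the sum by $CBN\|f\|_2\|g\|_2$, and the lemma follows.
\end{proof}

\end{document}
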